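\documentclass[12pt]{article}
\usepackage{amsfonts,amsmath,amssymb}
\newtheorem{theo}{Theorem}[section]
\newtheorem{pro}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\ep}{\varepsilon}
\newcommand{\pf}{\noindent{\bf Proof:} }
\newcommand{\fin}{\hfill$\square$\bigskip}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\Osc}{Osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\title{Area integrals and conjugate functions\\ for $p$-harmonic gradients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
On \'etend aux gradients des fonctions $p$-harmoniques, dans les domaines
lipschitziens, le th\'eor\`eme local de Calder\'on et Stein, l'\'equivalence
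entre int\'egrale d'aire et fonction maximale, et l'in\'egalit\'e maximale pour
les fonctions conjugu\'ees.

Fatou's theorem fails for $p$-harmonic functions when $p\ne2$. We prove that the
classical boundary theory nevertheless holds for their gradients, in Lipschitz
domains of any dimension and for all $1<p<\infty$. Nontangential boundedness,
nontangential convergence and finiteness of the area integral are equivalent
almost everywhere. The area integral and the maximal function are comparable in
every $L^q(w)$, $0<q<\infty$, $w\in A_\infty$. Both results hold for systems. For
scalar solutions, one transversal derivative controls the whole gradient. We also
show that harmonic measure on a Lipschitz minimal graph belongs to $A_\infty$.

{\bf MSC numbers 2020:} 35J92, 42B25, 31B25
\end{abstract}

\tableofcontents

\section{Introduction}

This paper addresses the question of how much of the boundary theory of harmonic
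functions survives for the $p$-Laplace equation. At the level of the solution,
Wolff showed in 1984 that even Fatou's theorem is false (\cite{W}). We settle the
question at the level of the gradient, where the answer is the opposite one: the
local Fatou theorem, the area theorem and the maximal theorem on conjugate
functions all hold. We make no assumption on the boundary values or on the
critical points of the solution. What was previously known is reviewed in
Section \ref{history}.

\subsection{Background}\label{background}

Let $n\ge2$, let $\varphi:\R^{n-1}\to\R$ have Lipschitz constant $\Lambda$, and set
$$\Omega=\{(x,t)\in\R^{n-1}\times\R:\ t>\varphi(x)\}.$$
Write $z_r(x)=(x,\varphi(x)+r)$. The height $d(z_r(x))=r$ is comparable to the
distance to $\partial\Omega$. For $\alpha>0$ consider the cone
$$\Gamma_\alpha(x)=\{z_r(y):\ |y-x|<\alpha r\}.$$
As $\alpha$ grows, these cones exhaust the usual nontangential approach regions.
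The maximal function and the area integral of a vector-valued function $Y$ are
$$N_\alpha Y(x)=\sup_{\Gamma_\alpha(x)}|Y|,\qquad
S_\alpha Y(x)=\Big(\int_{\Gamma_\alpha(x)}|\nabla Y|^2\,d^{\,2-n}\Big)^{1/2}.$$
A superscript $\ell$, as in $\Gamma_\alpha^\ell$, $N^\ell_\alpha$ or
$S_\alpha^\ell$, restricts the cone to $d<\ell$. A weight $w$ on $\R^{n-1}$ is in
$A_\infty$ if there are $C,\nu>0$ such that $w(E)\le C(|E|/|Q|)^\nu w(Q)$ for every
cube $Q$ and every measurable $E\subset Q$.

When $u$ is harmonic, $\nabla u$ is a system of conjugate harmonic functions, and
it has three basic properties.
\begin{enumerate}
\item Up to null sets, it is nontangentially bounded, it converges
nontangentially, and it has a finite truncated area integral at the same boundary
points.
\item Once its value at infinity is subtracted, its maximal function and its area
integral have comparable $L^q$ norms, $0<q<\infty$.
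\item Under a normalization at infinity, its maximal function is controlled in
these norms by that of $\partial_tu$. In the half-space this is the boundedness of
the Riesz transforms on Hardy spaces.
\end{enumerate}

Now fix $1<p<\infty$ and $m\ge1$. A map $u\in W^{1,p}_{loc}(\Omega;\R^m)$ is
$p$-harmonic if
$$\dv(|\nabla u|^{p-2}\nabla u)=0$$
in the weak sense. The natural differentiable quantity is
$$V=|\nabla u|^{(p-2)/2}\nabla u .$$
It is continuous and belongs to $W^{1,2}_{loc}$. Away from the critical points,
$|\nabla V|^2$ is comparable to $|\nabla u|^{p-2}|\nabla^2u|^2$.

The derivatives of $u$ solve a linear equation whose coefficients are functions of
$\nabla u$. This does not reduce the problem to the linear theory, even when there
are no critical points. Ellipticity alone gives no Fatou theorem for surface
measure (\cite{CFK}). The standard sufficient condition (\cite{KP}) is a Carleson
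measure estimate for the gradient of the coefficients, and here that is the
estimate to be proved.

\subsection{Main results}

In the next two theorems, $0<q<\infty$, $w\in A_\infty$ and $\alpha>0$. The
constants depend only on $n,m,p,\Lambda,\alpha,q$ and the $A_\infty$ constants of
$w$. Infima are taken over constant matrices $c$.

\begin{theo}\label{area}
Let $u:\Omega\to\R^m$ be $p$-harmonic. Then
\begin{equation}\label{SN}
C^{-1}\|S_\alpha V\|_{L^q(w)}\le\inf_c\|N_\alpha(V-c)\|_{L^q(w)}
\le C\|S_\alpha V\|_{L^q(w)} .
\end{equation}
\end{theo}

\begin{theo}\label{conj}
Let $u:\Omega\to\R$ be $p$-harmonic. Assume that $\nabla u$ is bounded on each set
$\Gamma_\alpha(x)\cap\{d>1\}$. Then
$$\inf_c\|N_\alpha(\nabla u-c)\|_{L^q(w)}\le C\|N_\alpha(\partial_tu)\|_{L^q(w)} .$$
\end{theo}

There are also two local statements. Their proofs use $u$ only near a piece of the
boundary, so they apply in bounded Lipschitz domains as well.

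\begin{theo}\label{local}
Let $u:\Omega\to\R^m$ be $p$-harmonic. For almost every $x\in\R^{n-1}$, the
following are equivalent:
\begin{enumerate}
\item[(i)] $\nabla u$ is bounded in $\Gamma^1_\alpha(x)$ for some $\alpha>0$;
\item[(ii)] $\nabla u$ has a finite nontangential limit at $z_0(x)$;
\item[(iii)] $S^1_\alpha V(x)<\infty$ for some, or for every, $\alpha>0$.
\end{enumerate}
If $m=1$, they are also equivalent, for almost every $x$, to
\begin{enumerate}
\item[(iv)] $\partial_tu$ is bounded in $\Gamma^1_\alpha(x)$ for some $\alpha>0$.
\end{enumerate}
\end{theo}

\begin{theo}\label{carleson}
Let $u:\Omega\to\R^m$ be $p$-harmonic. For every ball $B$ of radius $r$ centered on
$\partial\Omega$,
\begin{equation}\label{CM}
\int_{B\cap\Omega}|\nabla V|^2\,d\ \le\ C\,r^{n-1}\Big(\osc_{2B\cap\Omega}V\Big)^2,
\end{equation}
where $C$ depends only on $n,m,p,\Lambda$.
\end{theo}

The method also covers uniformly convex variational equations. This yields a
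theorem of F. and M. Riesz type for minimal hypersurfaces of any dimension.

\begin{cor}\label{minimal}
Let $\Sigma$ be the graph of a Lipschitz solution of the minimal surface equation
over a bounded Lipschitz domain of $\R^n$. Then the harmonic measure of the
Laplace--Beltrami operator of $\Sigma$ is in $A_\infty$ with respect to
$(n-1)$-dimensional Hausdorff measure on $\partial\Sigma$.
\end{cor}

\subsection{Earlier results}\label{history}

The closest results known to us are of three kinds.

\begin{itemize}
\item[I.] \emph{Linear equations.} For harmonic functions in the half-space,
property 1 is due to Calder\'on \cite{Ca} and Stein \cite{St}. Properties 2 and 3
are due to Fefferman and Stein \cite{FS}, after Burkholder, Gundy and Silverstein
\cite{BGS} in the plane. Dahlberg \cite{D1} proved the weighted area theorem in
Lipschitz domains. Systems with constant coefficients are treated in \cite{DKPV},
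and classes of equations with variable coefficients in \cite{KKPT}, \cite{KP}.

\item[II.] \emph{Boundary values of $p$-harmonic functions.} Wolff \cite{W} for
$p>2$, and Lewis \cite{L} for $p<2$, constructed bounded $p$-harmonic functions in
the half-plane whose radial limits exist only on a null set. Limits do exist on a
set of positive Hausdorff dimension (\cite{MW}, \cite{FGMS}).

\item[III.] \emph{Gradients of special solutions.} Lewis and Nystr\"om \cite{LN}
considered positive $p$-harmonic functions that vanish on a piece of a Lipschitz
boundary. They proved that the gradient converges nontangentially almost
everywhere on that piece. Their theory rests on the relation
$|\nabla u|\simeq u/d$ near the boundary, which excludes critical points.
\end{itemize}

For $p=2$ our theorems are contained in I. For $p\ne2$ we know of no earlier
version of Theorems \ref{area}--\ref{carleson} for general solutions, even in a
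half-plane.

\subsection{About the assumptions}

The Lipschitz constant $\Lambda$ need not be small. In Theorem \ref{area} neither
side is assumed to be finite. The growth condition in Theorem \ref{conj} is only
qualitative, and some such condition is needed, as solutions independent of $t$
show when $n\ge3$.

By II above, $\nabla u$ cannot be replaced by $u$ in Theorem \ref{local}. Nor does
that theorem follow from the quasiregularity of planar $p$-harmonic gradients. A
bounded analytic function composed with a quasiconformal map whose boundary values
are singular may lack radial limits almost everywhere.

\subsection{About the method}

The new ingredient is a differential inequality. Put
\begin{equation}\label{eT}
e=|\nabla u|^p=|V|^2,\qquad T=eI-p\,V^{\top}V .
\end{equation}
The stress tensor $T$ is divergence free. It is also classical that $e$ is a
subsolution of an elliptic equation with measurable coefficients (\cite{U}). We
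observe that these coefficients are a linear combination of $I$ and $T/e$, so that
the two facts combine into
\begin{equation}\label{key}
\dv\dv\big(2(p-1)\,e\,I-(p-2)(\log e)\,T\big)\ \ge\ c_p|\nabla V|^2 ,\qquad c_p>0.
\end{equation}
Here $\dv\dv M=\sum_{i,j}\partial_i\partial_jM_{ij}$. The left-hand side is an
operator with \emph{constant} coefficients, applied to a matrix that is bounded
whenever $\nabla u$ is. This removes the circularity described in Section
\ref{background}.

The real-variable tools are borrowed from the linear theory. We use the change of
variables of Dahlberg, Kenig and Stein (\cite{D2}), integrations by parts of the
kind found in \cite{DKPV}, stopping graphs as in \cite{KKPT}, and the
good-$\lambda$ method of Burkholder and Gundy \cite{BG}. In Section
\ref{criterion} we arrange them so that no linear equation is needed.

\section{A criterion for area integral estimates}\label{criterion}

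In this section $V:\Omega\to\R^k$ is any continuous map in $W^{1,2}_{loc}$ that is
$C^1$ on $\{V\ne0\}$. Cubes lie in $\R^{n-1}$, and $\ell$ denotes the side length
of $Q$.

\subsection{The criterion}

We consider three conditions.

\begin{itemize}
\item[$(DD)$] If $|V-c|\le\lambda$ on an open set $U\subset\Omega$, there is a
matrix field $M\in W^{1,2}_{loc}(U)$ with
$$|M|\le C\lambda^2,\qquad|\nabla M|\le C\lambda|\nabla V|,\qquad
|\nabla V|^2\le\dv\dv M\ \text{ in }\mathcal D'(U).$$

\item[$(TD)$] There are matrices $L_j(v,\zeta)$, $1\le j<n$, of class $C^1$ for
$v\ne0$ and $\zeta\in\R^{n-1}$, such that on $\{V\ne0\}$, for every $\zeta$,
$$\partial_tV=\sum_{j<n}L_j(V,\zeta)\,(\partial_j+\zeta_j\partial_t)V .$$
Moreover $|L_j|+|\partial_\zeta L_j|+|v|\,|\partial_vL_j|$ is bounded when $\zeta$
stays in a bounded set.

\item[$(O)$] For every ball $B$ of radius $r$ with $2B\subset\Omega$,
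$$\osc_BV\le C\Big(r^{2-n}\int_{2B}|\nabla V|^2\Big)^{1/2}.$$
\end{itemize}

The first is a double divergence inequality. The second says that the derivatives
tangent to a graph determine the transversal one.

\begin{theo}\label{abstract}
Condition $(DD)$ implies \eqref{CM} and the first inequality in \eqref{SN}.
Conditions $(TD)$ and $(O)$ imply the second inequality in \eqref{SN}.
\end{theo}

Testing $(DD)$ with a smooth cutoff gives, for balls as in $(O)$,
\begin{equation}\label{cacc}
r^{2-n}\int_B|\nabla V|^2\le C\sup_{2B}|V-c|^2 .
\end{equation}

\subsection{Coordinates above a graph}

Call $\psi:\R^{n-1}\to\R$ \emph{admissible} if it is smooth and Lipschitz and
$\inf(\psi-\varphi)>0$. Constants will depend on $\psi$ only through its Lipschitz
constant.

Write $\sigma_s=s^{1-n}\sigma(\cdot/s)$, and fix $\eta\in C_0^\infty(\R^{n-1})$ with
integral one. Set
$$h(x,s)=bs+\eta_s*\psi(x),\qquad\rho(x,s)=(x,h(x,s)),$$
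where $b$ is so large that $1\le\partial_sh\le2b$. The map $\rho$ is smooth up to
$s=0$. It is bi-Lipschitz from the upper half-space onto $\{t>\psi(x)\}$, and
$s\le h-\psi\le2bs$. For $\wt Y=Y\circ\rho$ we have
\begin{equation}\label{chain}
\partial_s\wt Y=\partial_sh\,(\partial_tY)\circ\rho,\qquad
\partial_j\wt Y=(\partial_jY)\circ\rho+\partial_jh\,(\partial_tY)\circ\rho
\quad(j<n).
\end{equation}
Put $\wh Q=Q\times(0,\ell)$. Double integrals are taken with respect to $dx\,ds$.

Let $\mathcal K$ be the class of functions
$k=\text{const}+\sum_l\sigma^l_s*\partial_l\psi$, with $\sigma^l\in C_0^\infty$. It
contains the components of $\nabla h$. Only finitely many kernels will occur. Each
$k\in\mathcal K$ is bounded, and
\begin{equation}\label{classK}
\partial_sk=\sum_{j<n}\partial_jk_j\ \text{ with }k_j\in\mathcal K,\qquad
\iint_{\wh Q}s|\nabla k|^2\le C|Q| .
\end{equation}
The first property follows from
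$\partial_s\sigma_s=-\sum_j\partial_j[(x_j\sigma)_s]$. For the second, $s\nabla k$
is a convolution of $\nabla\psi$ with dilates of compactly supported kernels of
mean zero. One applies Plancherel's theorem to the restriction of $\nabla\psi$ to
a fixed multiple of $Q$.

A \emph{cutoff between} two distinct fixed multiples $Q'\subset Q''$ of $Q$ is a
smooth function $\theta=\theta_1(x)\theta_2(s)$ with $0\le\theta\le1$ and
$|\nabla\theta|\le C/\ell$. It equals one on $\wh{Q'}$, and it vanishes outside
$\wh{Q''}$ and near the top and lateral faces of $\wh{Q''}$. Thus
$\iint s|\nabla\theta|^2+\iint|\nabla\theta|\le C|Q|$.

\begin{lem}\label{parts}
Let $f,g\in W^{1,2}(\wh Q)$, and assume that $f$ vanishes near the top and lateral
faces. Then, for $j<n$,
$$\Big|\iint f\,\partial_jg\Big|\le\iint s\,|\nabla f|\,|\nabla g| .$$
It is enough that $g$ be defined and in $W^{1,2}$ near the support of $f$.
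\end{lem}

\pf For smooth functions, write $1=\partial_ss$ and integrate by parts, first in
$s$ and then in $x_j$. This gives
$$\iint f\,\partial_jg=\iint s\,(\partial_jf\,\partial_sg-\partial_sf\,\partial_jg).$$
The general case follows by density. \fin

\subsection{From boundedness to the area integral}

\begin{pro}\label{box}
Assume $(DD)$, and let $\psi$ be admissible. If $|\wt V-c|\le\lambda$ on
$\wh{2Q}$, then
$$\iint_{\wh Q}s|\nabla\wt V|^2\le C\lambda^2|Q| .$$
\end{pro}

\pf Let $\theta$ be a cutoff between $Q$ and $2Q$, and set
$$I=\iint s\theta^2|\nabla\wt V|^2,\qquad R=\lambda(I|Q|)^{1/2}+\lambda^2|Q| .$$
The set $U=\rho(\wh{2Q})$ is relatively compact in $\Omega$. Hence $I<\infty$, and
the field $M$ given by $(DD)$ is in $W^{1,2}(U)$. It suffices to prove $I\le CR$.

The function $\Xi=(s\theta^2)\circ\rho^{-1}$ is nonnegative and Lipschitz, and it
vanishes on $\partial U$. Therefore
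$$I\le C\int_U\Xi\,|\nabla V|^2\le-C\int_U\dv M\cdot\nabla\Xi .$$
After the change of variables, the last integral is a finite sum of terms
$$\iint\beta\,D\wt M\,D'(s\theta^2).$$
Here $\wt M$ stands for one entry of the matrix, $D$ and $D'$ are coordinate
derivatives, and $\beta$ is a smooth function of $\nabla h$. The contribution of
$sD'(\theta^2)$ is $O(R)$ by the Cauchy--Schwarz inequality. We are left with the
terms $\iint\theta^2\beta\,D\wt M$.

If $D=\partial_j$ with $j<n$, Lemma \ref{parts} and \eqref{classK} bound such a
term by
$$C\lambda\iint s\,\theta\,(|\nabla\theta|+|\nabla^2h|)\,|\nabla\wt V|\le CR .$$

If $D=\partial_s$, integrate by parts in $s$. The boundary term and the term
containing $\partial_s\theta$ are $O(\lambda^2|Q|)$. There remains
$\iint\theta^2\wt M\,\partial_s\beta$. By the chain rule and \eqref{classK},
$\partial_s\beta$ is a sum of terms $\beta'\partial_jk$, where $j<n$,
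$k\in\mathcal K$ and $\beta'$ is a smooth function of $\nabla h$. Lemma
\ref{parts} gives
\begin{align*}
\Big|\iint\theta^2\wt M\beta'\,\partial_jk\Big|
&\le C\iint_{\wh{2Q}}s\big(\lambda\theta|\nabla\wt V|+\lambda^2|\nabla\theta|
+\lambda^2|\nabla^2h|\big)|\nabla k|\\
&\le CR .
\end{align*}
This completes the proof. \fin

\begin{cor}\label{NtoS}
Assume $(DD)$. There is $K=K(n,\Lambda,\alpha)$ such that, if $E\subset Q$ is
measurable and $N_{2\alpha}^{K\ell}(V-c)\le\mu$ on $E$, then
$$\int_E(S^\ell_\alpha V)^2\le C\mu^2|Q| .$$
\end{cor}

\pf Let $g=\dist(\cdot,E)/(2\alpha)$ and $Q'=(1+2\alpha)Q$. For small $\ep>0$,
choose by mollification an admissible $\psi$ between $\varphi+g+\ep$ and
$\varphi+g+2\ep$. If $K$ is large, $\rho(\wh{2Q'})$ lies in the union of the cones
$\Gamma^{K\ell}_{2\alpha}(x)$, $x\in E$. So Proposition \ref{box} applies to $Q'$
with $\lambda=\mu$.

Let $W$ be the union of the cones $\Gamma_\alpha^\ell(x)$, $x\in E$. On $W$ we have
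$g\le d/2$. The points of $W$ with $d>8\ep$ therefore lie in $\rho(\wh{Q'})$ and
satisfy $s\simeq d$. Letting $\ep\to0$, we get
$\int_W|\nabla V|^2d\le C\mu^2|Q|$. Fubini's theorem concludes. \fin

\subsection{From the area integral to the oscillation}

Given $\alpha$, choose $\kappa\in(0,1/8)$ so small that the balls
$$B_r(x)=B(z_r(x),\kappa r)$$
satisfy $2B_r(x)\subset\Gamma_\alpha(x)\cap\{r/2<d<2r\}$. Then fix $a>0$ with
$a<\alpha/3$ and $a\le\kappa/(4+4\Lambda)$. In particular,
\begin{equation}\label{narrow}
|y-x|\le ar\quad\Longrightarrow\quad z_r(y)\in B_r(x).
\end{equation}
Denote the vertical oscillation by
$$\Osc^\ell Y(x)=\osc_{0<r\le\ell}Y(z_r(x)).$$

The next lemma uses no equation. It bounds the measure of the set where this
oscillation is large by a single integral.

\begin{lem}\label{stop}
There are constants $K$ and $C$, depending on $n,\Lambda,\alpha$, with the
following property. Let $Y$ be continuous, let $E\subset Q$ be measurable, and
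assume that
\begin{equation}\label{bloch}
\osc_{B_r(x)}Y\le\mu\qquad\text{for }x\in E,\ 0<r\le K\ell .
\end{equation}
Let $\lambda\ge C\mu$, and suppose that
$E_\lambda=\{x\in E:\Osc^\ell Y(x)>6\lambda\}$ has positive measure. Then there are
a vector $c$, finitely many points $x_i\in E$, an admissible $\psi$ with Lipschitz
constant at most $\Lambda+1/a$, and a smooth function $G$ such that:
\begin{enumerate}
\item[(a)] every point $z_r(y)$ in the closure of $\rho(\wh{12Q})$ satisfies
$r<K\ell$, $|y-x_i|\le ar$ for some $i$, and $|Y(z_r(y))-c|\le3\lambda$;
\item[(b)] $|\nabla^jG|\le C_j\lambda^{-j}$ for all $j$, and $\nabla G(v)=0$ for
$|v|<\lambda/8$;
\item[(c)] for a cutoff $\theta$ between $3Q$ and $4Q$,
$$|E_\lambda|\le C\,\Big|\iint\theta\,\nabla G(\wt Y)\cdot\partial_s\wt Y\Big| .$$
\end{enumerate}
\end{lem}

\pf We take $K\ge\sqrt n/a$, and large enough for the height bound below. Fix
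$x_0\in E$ and put $c=Y(z_\ell(x_0))$. By \eqref{narrow},
$z_{K\ell}(x_0)\in B_{K\ell}(x)$ for all $x\in E$. Applying \eqref{bloch} along a
chain of boundedly many balls, we obtain, if $\lambda/\mu$ is large,
\begin{equation}\label{top}
|Y-c|\le\lambda/16\quad\text{on }B_r(x),\qquad x\in E,\ \ell\le r\le K\ell .
\end{equation}
For $x\in E_\lambda$, let $\tau(x)$ be the largest $r\le\ell$ with
$|Y(z_r(x))-c|=2\lambda$. Then
\begin{equation}\label{stopping}
\begin{aligned}
|Y-c|&\le3\lambda&&\text{on }B_r(x),\quad\tau(x)\le r\le K\ell,\\
|Y-c|&\ge\lambda&&\text{on }B_{\tau(x)}(x).
\end{aligned}
\end{equation}

By Vitali's lemma there are finitely many $x_i\in E_\lambda$ such that, with
$\tau_i=\tau(x_i)$, the discs $\{|y-x_i|<2a\tau_i\}$ are disjoint and
$|E_\lambda|\le C\sum\tau_i^{n-1}$. Put
$$g(y)=\min_i\big(\tau_i+|y-x_i|/a\big).$$
Choose by mollification an admissible $\psi$ between $\varphi+g$ and
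$\varphi+g+a\min\tau_i$.

On $12Q$ we have $g\le C\ell$, with $C$ independent of $K$. So the heights in the
closure of $\rho(\wh{12Q})$ are less than $K\ell$ if $K$ is large. If $r\ge g(y)$,
there is $i$ with $r\ge\tau_i$ and $|y-x_i|\le ar$. Now (a) follows from
\eqref{narrow} and \eqref{stopping}.

Let $\chi$ be a smooth nondecreasing function, equal to $0$ on $[0,1/2]$ and to $1$
on $[1,\infty)$. Define
$$G(v)=\begin{cases}\chi(|v-c|/\lambda)&\text{if }|c|\le\lambda/4,\\
\chi(8|v-c|/\lambda)&\text{if }|c|>\lambda/4.\end{cases}$$
Then (b) holds. Moreover $G(v)=0$ for $|v-c|\le\lambda/16$, and $G(v)=1$ for
$|v-c|\ge\lambda$.

Consider the discs $D_i=\{|y-x_i|<a^2\tau_i\}\subset3Q$. The disjointness of the
larger discs gives $\tau_i\le g\le(1+a)\tau_i$ on $D_i$. For $y\in D_i$, the point
$\rho(y,0)$ is therefore at distance at most
$((1+\Lambda)a^2+2a)\tau_i<\kappa\tau_i$ from $z_{\tau_i}(x_i)$. By
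\eqref{stopping}, $G(\wt Y(y,0))=1$ on $D_i$. By (a) and \eqref{top}, $G(\wt Y)$
vanishes where $\partial_s\theta\ne0$. Hence
$$\sum_i|D_i|\le\int\theta(y,0)\,G(\wt Y(y,0))\,dy
=-\iint\theta\,\partial_s[G(\wt Y)],$$
which proves (c). The last integral is understood in the sense of distributions if
$Y$ is only continuous; in our applications $G(\wt Y)$ is in $W^{1,2}$. \fin

\begin{pro}\label{StoN}
Assume $(TD)$ and $(O)$, and let $K$ be as in Lemma \ref{stop}. If $E\subset Q$ is
measurable and $S_\alpha^{2K\ell}V\le\mu$ on $E$, then, for all $\lambda>0$,
$$|\{x\in E:\ \Osc^\ell V(x)>\lambda\}|\le C\,\frac\mu\lambda\,|Q| .$$
\end{pro}

\pf By $(O)$, condition \eqref{bloch} holds for $Y=V$ with $C\mu$ in place of
$\mu$. We may assume that $\lambda/\mu$ is large. It is then enough to estimate the
integral in Lemma \ref{stop}(c).

We first claim that
\begin{equation}\label{energy}
I:=\iint_{\wh{4Q}}s|\nabla\wt V|^2\le C\mu^2|Q| .
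\end{equation}
For $y\in\R^{n-1}$, let $x(y)$ be a point nearest to $y$ among the $x_i$. Suppose
that $z_r(y')\in\rho(\wh{4Q})$ and $|y-y'|<ar$. By (a),
$|y'-x(y)|\le3ar<\alpha r$, so $z_r(y')\in\Gamma_\alpha^{K\ell}(x(y))$. Since
$s\le d$, Fubini's theorem gives
$$I\le C\int_{CQ}\big(S_\alpha^{K\ell}V(x(y))\big)^2\,dy ,$$
and \eqref{energy} follows.

By $(TD)$ and \eqref{chain}, the integral in (c) equals
$\sum_{j<n}\iint f_j\,\partial_j\wt V$, where
$$f_j=\theta\,\partial_sh\,\nabla G(\wt V)^{\top}L_j(\wt V,\nabla_xh).$$
Because $\nabla G$ vanishes on $\{|v|<\lambda/8\}$,
$$|\nabla f_j|\le C\lambda^{-2}|\nabla\wt V|
+C\lambda^{-1}(|\nabla\theta|+|\nabla^2h|).$$
Lemma \ref{parts}, \eqref{classK} and \eqref{energy} now give
$$|E_\lambda|\le C\lambda^{-2}I+C\lambda^{-1}(I|Q|)^{1/2}\le C(\mu/\lambda)|Q| ,$$
as required. \fin

\subsection{Good-$\lambda$ inequalities}

Recall that the norms $\|N_\alpha Y\|_{L^q(w)}$ for different apertures are
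comparable. Indeed, on $\{N_{\alpha'}Y>\lambda\}$ the Hardy--Littlewood maximal
function of the indicator of $\{N_\alpha Y>\lambda\}$ is bounded below, and the
maximal operator is bounded on $L^r(w)$ for some finite $r$. Recall also that
$w(\R^{n-1})=\infty$.

\begin{lem}\label{good}
Let $Y$ be continuous on $\Omega$, and let $H\ge0$ be measurable on $\R^{n-1}$.
Assume that $\osc_{B_r(x)}Y\le CH(x)$ for all $x$ and $r$. Assume also that, for
all cubes $Q$ and all $\mu,\lambda>0$,
\begin{equation}\label{weak}
|\{x\in Q:\ H(x)\le\mu,\ \Osc^\ell Y(x)>\lambda\}|\le C(\mu/\lambda)^{1/2}|Q| .
\end{equation}
Then $\inf_c\|N_\alpha(Y-c)\|_{L^q(w)}\le C\|H\|_{L^q(w)}$.
\end{lem}

\pf Suppose that $H\in L^q(w)$, and set
$$f(x)=\osc_{\ep\le r\le1/\ep}Y(z_r(x)).$$
This function is continuous and at most $C_\ep H$, so it belongs to $L^q(w)$. In
particular $\{f>\lambda\}$ is a proper open subset of $\R^{n-1}$.

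Let $Q$ be one of its Whitney cubes, and choose $x_Q$ at distance at most $C\ell$
from $Q$ with $f(x_Q)\le\lambda$. By \eqref{narrow} there is a constant $J$ such
that $z_r(x_Q)\in B_r(x)$ for $x\in Q$ and $r\ge J\ell$. Thus
$$f(x)\le\lambda+CH(x)+\Osc^{J\ell}Y(x),\qquad x\in Q.$$
For small $\gamma>0$, inequality \eqref{weak} on $JQ$ gives
$$|\{x\in Q:\ f>3\lambda,\ H\le\gamma\lambda\}|\le C\gamma^{1/2}|Q| .$$
Using the $A_\infty$ condition and summing over $Q$, we find
$$w\{f>3\lambda\}\le C\gamma^{\nu/2}\,w\{f>\lambda\}+w\{H>\gamma\lambda\}.$$
Integrate against $\lambda^{q-1}d\lambda$ and take $\gamma$ small. This gives
$\|f\|_{L^q(w)}\le C\|H\|_{L^q(w)}$, uniformly in $\ep$. The same bound follows for
the oscillation $f_0(x)$ of $Y$ along the whole vertical ray over $x$.

Since $w$ has infinite mass, there are points $x$ at which $f_0+H$ is arbitrarily
small. For any $y$, the point $z_r(y)$ lies in $B_r(x)$ when $r$ is large. Hence
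$Y(z_r(y))$ has a limit $c$ as $r\to\infty$, and $c$ does not depend on $y$. By
\eqref{narrow}, $N_a(Y-c)\le f_0+CH$. It remains to change the aperture. \fin

\noindent{\bf Proof of Theorem \ref{abstract}:} The second inequality in
\eqref{SN} follows from $(O)$, Proposition \ref{StoN} and Lemma \ref{good}, with
$Y=V$ and $H=S_\alpha V$.

For \eqref{CM}, let $\ell$ be a small fixed multiple of $r$. The part of $B$ where
$d\ge\ell$ is handled by \eqref{cacc}. For the rest, apply Proposition \ref{box} to
boundedly many cubes of side $\ell$, with
$\varphi+\ep\le\psi\le\varphi+2\ep$, and let $\ep\to0$.

We turn to the first inequality in \eqref{SN}. Assume that
$H=N_{4\alpha}(V-c)$ is in $L^q(w)$. Let $0\le\chi\le1$ be a Lipschitz function on
$\R^{n-1}$, equal to one for $|y|\le\alpha$ and to zero for $|y|\ge2\alpha$. Define
$f\ge0$ by
$$f(x)^2=\int_\ep^{1/\ep}\!\!\int\chi\Big(\frac{y-x}r\Big)
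|\nabla V(z_r(y))|^2\,r^{2-n}\,dy\,dr .$$
By \eqref{cacc}, for every $r>0$,
\begin{equation}\label{layer}
\int_{\Gamma_{3\alpha}(x)\cap\{r<d<2r\}}|\nabla V|^2d^{\,2-n}\le CH(x)^2 .
\end{equation}
So the continuous function $f$ is at most $C_\ep H$.

Take a Whitney cube $Q$ of $\{f>\lambda\}$ and a point $x_Q$ as before. Choose
$J\ge1$ so that $|x-x_Q|\le\alpha J\ell$ on $Q$. At heights $r\ge J\ell$, the
weights defining $f(x)$ and $f(x_Q)$ are supported in $\Gamma_{3\alpha}(x)$ and
differ by at most $C\ell/r$. Summing \eqref{layer} over dyadic heights, we obtain
$$f(x)^2\le\lambda^2+CH(x)^2+\big(S_{2\alpha}^{J\ell}V(x)\big)^2,\qquad x\in Q .$$
For small $\gamma$, Corollary \ref{NtoS} on $JQ$ and Chebyshev's inequality give
$$|\{x\in Q:\ f>2\lambda,\ H\le\gamma\lambda\}|\le C\gamma^2|Q| .$$
As in Lemma \ref{good}, $\|f\|_{L^q(w)}\le C\|H\|_{L^q(w)}$. Let $\ep\to0$. \fin

\section{Application to $p$-harmonic maps}

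From now on $u:\Omega\to\R^m$ is $p$-harmonic and
$V=|\nabla u|^{(p-2)/2}\nabla u$.

We use the following interior regularity theorem (\cite{U}; for all $p$, and in
this form, \cite{DSV}). The gradient $\nabla u$ is locally H\"older continuous,
and $V\in W^{1,2}_{loc}$. There are $C,\gamma_0>0$, depending on $n,m,p$, such
that, for all balls $B\subset\Omega$ and $0<\delta<1$,
\begin{equation}\label{decay}
\frac1{|\delta B|}\int_{\delta B}|V-V_{\delta B}|^2
\le\frac{C\delta^{2\gamma_0}}{|B|}\int_B|V-V_B|^2 ,
\end{equation}
where $V_B$ is the mean of $V$ over $B$. By Schauder theory, $u$ is smooth on
$\{\nabla u\ne0\}$.

\subsection{Proof of the area theorem}

Theorems \ref{area} and \ref{carleson} follow from Theorem \ref{abstract} once its
three conditions are verified. Condition $(O)$ is obtained from \eqref{decay} by
summing over dyadic radii and applying the Poincar\'e inequality. The next two
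lemmas give the others.

\begin{lem}\label{TD}
Both $\nabla u$ and $V$ satisfy $(TD)$, with matrices $L_j$ that are smooth for
$v\ne0$ and homogeneous of degree zero in $v$.
\end{lem}

\pf Let $X\ne0$ be an $m\times n$ matrix with columns $X_i$. For a symmetric array
$H=(H_{ik})$ of vectors in $\R^m$, put
$$\mathcal L_XH=\sum_iH_{ii}+(p-2)|X|^{-2}\sum_{i,k}(X_k\cdot H_{ik})\,X_i .$$
The equation reads $\mathcal L_{\nabla u}\nabla^2u=0$. Let
$Z_j=\mathbf e_j+\zeta_j\mathbf e_n$, and consider the linear map
$$\Theta:H\longmapsto(HZ_1,\dots,HZ_{n-1},\mathcal L_XH).$$

This map is injective. If all the $HZ_j$ vanish, then $H_{ik}=\xi\,N_iN_k$, where
$\xi\in\R^m$ and $N$ is a unit vector orthogonal to the $Z_j$. In that case
$$\xi\cdot\mathcal L_XH=|\xi|^2+(p-2)|X|^{-2}(\xi\cdot XN)^2
\ge\min(1,p-1)|\xi|^2 .$$

The left inverse $(\Theta^*\Theta)^{-1}\Theta^*$ is smooth in $(X,\zeta)$ and
homogeneous of degree zero in $X$. This proves the statement for $\nabla u$. For
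$V$, conjugate by the differential of $X\mapsto|X|^{(p-2)/2}X$, which is
invertible and homogeneous. \fin

\begin{lem}\label{DD}
The field $V$ satisfies $(DD)$.
\end{lem}

\pf Let $e$ and $T$ be as in \eqref{eT}. On $\{e>0\}$ the equation gives
$$\sum_k\partial_kT_{ik}
=\partial_ie-p|\nabla u|^{p-2}\sum_k\partial_ku\cdot\partial_i\partial_ku=0 .$$
Since $T$ is quadratic in $V$, it belongs to $W^{1,2}_{loc}$, and its gradient
vanishes almost everywhere on $\{e=0\}$. So $\dv T=0$ in $\Omega$.

\medskip
\emph{Step 1: an identity on $\{e>0\}$.} Set
\begin{equation}\label{matrixA}
A=I+(p-2)\frac{V^{\top}V}e=\frac{2(p-1)}p\,I-\frac{p-2}p\,\frac Te .
\end{equation}
The matrix $V^{\top}V/e$ is nonnegative with trace one, so $A\ge\min(1,p-1)I$.

Write $F_i=|\nabla u|^{p-2}\partial_iu$. Direct differentiation gives
\begin{align*}
\sum_k\partial_ku\cdot\partial_kF_i&=\frac1p(A\nabla e)_i,\\
\sum_{i,k}\partial_i\partial_ku\cdot\partial_kF_i
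&=|\nabla u|^{p-2}\Big(|\nabla^2u|^2+(p-2)\big|\nabla|\nabla u|\big|^2\Big)=:P .
\end{align*}
Note that $P\simeq|\nabla V|^2$. Take the divergence of the first identity and use
$\sum_i\partial_iF_i=0$. This gives the classical formula $\dv(A\nabla e)=pP$.

Let $f$ and $g$ be smooth on $(0,\infty)$ with $g'(e)=f'(e)/e$, and define
$$M_{f,g}=\frac{2(p-1)}p\,f(e)\,I-\frac{p-2}p\,g(e)\,T .$$
From $\dv T=0$ and \eqref{matrixA} we get $\dv M_{f,g}=f'(e)A\nabla e$. Therefore
\begin{equation}\label{identity}
\dv\dv M_{f,g}=p\,f'(e)\,P+f''(e)\,A\nabla e\cdot\nabla e .
\end{equation}

\medskip
\emph{Step 2: crossing the critical set.} Choose smooth convex functions $f_\ep$
that vanish near $0$, with $0\le f_\ep'\le1$ and $f'_\ep\to1$ on $(0,\infty)$. Put
$g_\ep(e)=\int_1^ef_\ep'(s)\,ds/s$.

Replacing $g_\ep$ by $g_\ep-g_\ep(0)$ changes $M_{f_\ep,g_\ep}$ by a constant
multiple of $T$, which has no divergence. The new field vanishes near $\{e=0\}$,
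so it is smooth in $\Omega$. By \eqref{identity} and convexity,
$$\dv\dv M_{f_\ep,g_\ep}\ge p\,f_\ep'(e)P\qquad\text{in }\mathcal D'(\Omega).$$
We have $|g_\ep(e)|\le|\log e|$ and $|T|\le Ce$, and $\nabla V=0$ almost everywhere
on $\{e=0\}$. Dominated convergence gives \eqref{key} in $\mathcal D'(\Omega)$.

The matrix in \eqref{key} is a $C^1$ function of $V$, so it is bounded and
Lipschitz on $\{|V|\le1\}$. The equation is invariant under multiplication of $u$
by a constant. Hence $(DD)$ holds when $c=0$. It then holds whenever
$|c|\le K_0\lambda$, for any fixed $K_0$, because $|V|\le(K_0+1)\lambda$ on $U$.

\medskip
\emph{Step 3: the case $|c|>K_0\lambda$.} By homogeneity we may assume that
$|c|=1$, so that $\lambda<1/K_0$. If $K_0$ is large, $u$ is smooth on $U$, and
there
$$|\nabla u-c|+|e-1|\le C\lambda,\qquad|\nabla^2u|\simeq|\nabla V| .$$

Let $M_1=M_{f,g}$ with $f=(e-1)^2$ and $g=2(e-1-\log e)$. By \eqref{identity},
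$$\dv\dv M_1\ge C^{-1}|\nabla e|^2-C\lambda|\nabla^2u|^2 .$$
Next put $Z=\nabla u-c$ and $M_2=|Z|^2I-Z^{\top}Z$. In $\dv\dv M_2$ the third
derivatives cancel, and
$$\dv\dv M_2=|\nabla^2u|^2-|\Delta u|^2 .$$
The equation gives
$|\Delta u|\le|p-2|\,\big|\nabla|\nabla u|\big|\le C|\nabla e|$. So there is $C_1$,
independent of $K_0$, such that
$$\dv\dv(M_2+C_1M_1)\ge(1-CC_1\lambda)|\nabla^2u|^2 .$$
Fix $K_0$ so that $CC_1/K_0\le1/2$. Both fields satisfy $|M_i|\le C\lambda^2$ and
$|\nabla M_i|\le C\lambda|\nabla V|$. A constant multiple of $M_2+C_1M_1$ has the
required properties. \fin

\subsection{Conjugate functions}

Here $m=1$. We prove Theorem \ref{conj} by checking the two hypotheses of Lemma
\ref{good} for $Y=\nabla u$ and $H=N_\alpha(\partial_tu)$.

\begin{lem}\label{contract}
There is $\delta\in(0,1/4)$ such that, for all $x$ and $r$,
$$\osc_{B_{\delta r}(x)}\nabla u\le\frac12\osc_{B_r(x)}\nabla u
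+C\,N_\alpha^{2r}(\partial_tu)(x).$$
\end{lem}

\pf There is $\gamma_1\in(0,1)$ such that, for every ball $B$ of radius $R$ with
$2B\subset\Omega$ and every affine function $l$,
\begin{equation}\label{schauder}
\sup_B|\nabla u-\nabla l|+R^{\gamma_1}[\nabla u]_{C^{\gamma_1}(B)}
\le\frac CR\sup_{2B}|u-l| .
\end{equation}
To see this, normalize so that $R=1$ and $\sup_{2B}|u-l|=1$. When $|\nabla l|$ is
bounded, \eqref{schauder} is the usual interior $C^{1,\gamma_1}$ estimate. When
$|\nabla l|$ is large, apply that estimate to $u/|\nabla l|$. By interpolation,
$\nabla u/|\nabla l|$ is close to a unit vector on $\frac32B$, and it has bounded
H\"older norm there. Then $\mathcal L_{\nabla u}\nabla^2(u-l)=0$ is a uniformly
elliptic equation with H\"older coefficients, and Schauder's estimate gives
\eqref{schauder}.

Put $o=\osc_{B_r(x)}\nabla u$. Let $B'$ be the ball with center $z_r(x)$ and radius
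$2\kappa\delta r$. Apply \eqref{schauder} on $\frac12B_r(x)$, with $l$ tangent to
$u$ at the center. This gives $|u-l|\le C\delta^{1+\gamma_1}r\,o$ on $B'$.

The ball $2B_{\delta r}(x)$ is a vertical translate of $B'$. The segments joining
corresponding points lie in $\Gamma_\alpha^{2r}(x)$ and have length less than $r$.
So on $2B_{\delta r}(x)$, the function $u$ differs from an affine function by at
most
$$C\delta^{1+\gamma_1}r\,o+r\,N_\alpha^{2r}(\partial_tu)(x).$$
Apply \eqref{schauder} once more, and choose $\delta$ small. \fin

\begin{pro}\label{onederiv}
Let $K$ be as in Lemma \ref{stop}, and let $E\subset Q$ be measurable. Assume that
$$\sup_{B_r(x)}|\partial_tu|+\osc_{B_r(x)}\nabla u\le\mu
\qquad\text{for }x\in E,\ 0<r\le K\ell .$$
Then, for all $\lambda>0$,
$$|\{x\in E:\ \Osc^\ell\nabla u(x)>\lambda\}|\le C(\mu/\lambda)^{1/2}|Q| .$$
\end{pro}

\pf We apply Lemma \ref{stop} to $Y=\nabla u$. By homogeneity we may take
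$\lambda=1$, and we may assume that $\mu$ is small. Put $v=\partial_tu$. By (a) and
\eqref{narrow},
$$|\wt Y-c|\le3,\qquad|\wt v|\le\mu\qquad\text{on }\wh{12Q}.$$
We must bound the integral in (c) by $C\mu^{1/2}|Q|$.

\medskip
\emph{Step 1: a bound for all second derivatives.} Let
$\mathcal O=\wh{6Q}\cap\{|\wt Y|>1/100\}$. On this set $\wt Y$ is smooth and
$|\wt Y|\simeq1+|c|$, so
$|\nabla\wt V|\simeq(1+|c|)^{(p-2)/2}|\nabla\wt Y|$. The oscillation of $\wt V$ on
$\wh{12Q}$ is at most $C(1+|c|)^{(p-2)/2}$. Proposition \ref{box} gives
\begin{equation}\label{allsecond}
\iint_{\mathcal O}s|\nabla\wt Y|^2\le C|Q| .
\end{equation}

\medskip
\emph{Step 2: an integration by parts.} Consider functions of the form
\begin{equation}\label{coeff}
f=\theta'\,\beta(\wt Y,\nabla h).
\end{equation}
Here $\theta'$ is a cutoff between two multiples of $Q$ contained in $6Q$. The
function $\beta$ is smooth and vanishes for $|\wt Y|\le1/50$, and its derivatives
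of order at most two are bounded on the relevant range, uniformly in $c$. By
\eqref{classK} and \eqref{allsecond}, $\iint s|\nabla f|^2\le C|Q|$.

We claim that, for $\omega=\wt v$ or $\omega=\wt v^{\,2}$, and for every coordinate
derivative $D$,
\begin{equation}\label{claim}
\Big|\iint f\,D\omega\Big|\le C|Q|\sup_{\wh{6Q}}|\omega|
+C\Big(|Q|\iint_{\supp f}s|\nabla\omega|^2\Big)^{1/2}.
\end{equation}
For $D=\partial_j$ with $j<n$, this follows from Lemma \ref{parts}.

For $D=\partial_s$, integrate by parts. The boundary term and the term containing
$\partial_s\theta'$ are bounded by $C|Q|\sup|\omega|$. In the remaining terms,
express $\partial_s\wt Y$ by Lemma \ref{TD} and \eqref{chain}, and
$\partial_s\nabla h$ by \eqref{classK}. We obtain finitely many integrals
$$\iint\omega f'\,\partial_jk,\qquad j<n .$$
In each of them, $k$ is a component of $\wt Y$ or belongs to $\mathcal K$. The
function $f'$ is bounded, is supported in $\supp f$, and satisfies
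$\iint s|\nabla f'|^2\le C|Q|$. By Lemma \ref{parts}, such an integral is at most
$$\iint_{\supp f}s\,\big(|\omega|\,|\nabla f'|+|f'|\,|\nabla\omega|\big)|\nabla k| $$
in absolute value. The Cauchy--Schwarz inequality, \eqref{classK} and
\eqref{allsecond} give \eqref{claim}.

\medskip
\emph{Step 3: the derivatives of $v$ are small.} Differentiate the equation with
respect to $t$, divide by $(1+|c|)^{p-2}$ and change variables. On $\mathcal O$
this gives
$$\dv(\mathcal A\nabla\wt v)=0 .$$
The matrix $\mathcal A$ is symmetric and uniformly elliptic. It is a smooth
function of $(\wt Y,\nabla h)$, with bounds independent of $c$.

Choose $f_0\ge0$ of the form \eqref{coeff}, equal to one on
$\wh{4Q}\cap\{|\wt Y|\ge1/8\}$. Testing with $sf_0\wt v$, we get
$$\iint sf_0\,\mathcal A\nabla\wt v\cdot\nabla\wt v
=-\iint s\,\wt v\,\mathcal A\nabla\wt v\cdot\nabla f_0
-\frac12\iint f_0\,\mathcal A\mathbf e_n\cdot\nabla(\wt v^{\,2}).$$
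Recall that $|\wt v|\le\mu$ and $|\nabla\wt v|\le|\nabla\wt Y|$. The first term on
the right is $O(\mu|Q|)$ by \eqref{allsecond}. So is the second, by \eqref{claim}
with $\omega=\wt v^{\,2}$ and \eqref{allsecond}. Therefore
\begin{equation}\label{small}
\iint sf_0|\nabla\wt v|^2\le C\mu|Q| .
\end{equation}

\medskip
\emph{Step 4: conclusion.} Since $\partial_tY=\nabla v$, the integral in (c) is a
sum of terms $\iint fD\wt v$. By (b), each $f$ has the form \eqref{coeff}, and
$f_0=1$ on its support. By \eqref{claim} and \eqref{small}, each term is
$O((\mu+\mu^{1/2})|Q|)$. \fin

\noindent{\bf Proof of Theorem \ref{conj}:} Iterate Lemma \ref{contract} from the
height $\delta^{-j}r$ down to $r$, and let $j\to\infty$. The assumption at infinity
makes the initial term disappear. Hence
$$\osc_{B_r(x)}\nabla u\le C\,N_\alpha(\partial_tu)(x)$$
for all $x$ and $r$. Proposition \ref{onederiv} now gives \eqref{weak}, and Lemma
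\ref{good} concludes. \fin

\section{The local theorem}

We prove Theorem \ref{local}. The functions $N_\alpha^\ell$ and $S_\alpha^\ell$ are
lower semicontinuous. By countable exhaustion, we may fix the aperture and work on
a compact set $E$ where the quantity assumed to be finite is uniformly bounded.
The map $\nabla u\mapsto V$ is a homeomorphism, so boundedness and convergence mean
the same for the two fields. It is clear that (ii) implies (i), and that (i)
implies (iv).

\medskip
\emph{(i) implies (iii) for some aperture.} Apply Corollary \ref{NtoS}, with
aperture $\alpha/2$, to cubes with $K\ell<1$. It shows that
$S^\ell_{\alpha/2}V<\infty$ almost everywhere on $E$. The rest of the truncated
cone is relatively compact in $\Omega$.

\medskip
\emph{The aperture in (iii) is irrelevant.} Suppose that $S^1_\alpha V$ is bounded
on $E$, and let $\alpha'>\alpha$. For $\ell<1$, let $E^\ell$ be the set of $x\in E$
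with the following property: whenever $r<\ell$ and $|y-x|<\alpha'r$, the set $E$
fills at least half of the disc with center $y$ and radius $\alpha r$. Every
density point of $E$ belongs to $E^\ell$ for $\ell$ small. By Fubini's theorem,
$$\int_{E^\ell}(S^\ell_{\alpha'}V)^2\le C\int_E(S^\ell_\alpha V)^2<\infty .$$

\medskip
\emph{(iii) implies (ii).} On $E$, the function $S_\alpha^\ell V$ decreases to zero
with $\ell$. By Egorov's theorem we may assume that the convergence is uniform.
Cover $E$ by the cubes of a grid of small side $\ell$ that meet it. Their total
measure is bounded independently of $\ell$. By Proposition \ref{StoN}, for each
$\lambda>0$,
$$|\{x\in E:\ \Osc^\ell V(x)>\lambda\}|
\le\frac{C_E}\lambda\sup_ES_\alpha^{2K\ell}V\longrightarrow0\qquad(\ell\to0).$$
So $V$ has a vertical limit almost everywhere on $E$.

For any $\alpha'$, condition $(O)$ and a chain of balls give
$$\sup_{|y-x|<\alpha'r}|V(z_r(y))-V(z_r(x))|\le C\,S_{2\alpha'}^{2r}V(x).$$
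By the previous paragraph, the right-hand side tends to zero with $r$ for almost
every $x\in E$. The limit is therefore nontangential.

\medskip
\emph{(iv) implies (i) when $m=1$.} Suppose that $N^1_\alpha(\partial_tu)$ is
bounded on $E$. By compactness, the oscillation of $\nabla u$ on $B_r(x)$ is
bounded for $x\in E$ and $\delta/2\le r\le1/2$. Lemma \ref{contract} extends this
bound to all $r\le1/2$.

Proposition \ref{onederiv} thus applies, with a finite $\mu$, on all cubes with
$K\ell\le1/2$. Letting $\lambda\to\infty$, we find that
$\Osc^\ell\nabla u<\infty$ almost everywhere on $E$. At such a point $x$, the
gradient is bounded on the union of the balls $B_r(x)$, $r\le\ell$. By
\eqref{narrow}, it is bounded in $\Gamma^1_a(x)$. \fin

\section{Convex integrands and minimal graphs}

\begin{theo}\label{convex}
Let $\Phi\in C^\infty(\R^n)$ satisfy, for some $C_0$ and all $\xi$,
$$C_0^{-1}I\le\nabla^2\Phi(\xi)\le C_0I,\qquad|\xi|\,|\nabla^3\Phi(\xi)|\le C_0 .$$
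Let $u\in W^{1,2}_{loc}(\Omega)$ solve $\dv\nabla\Phi(\nabla u)=0$. Then
\eqref{SN}, \eqref{CM} and the equivalence of (i)--(iii) in Theorem \ref{local}
hold with $V=\nabla u$.
\end{theo}

\pf The derivatives of $u$ solve a uniformly elliptic equation with coefficient
matrix $\mathcal A=\nabla^2\Phi(\nabla u)$. By De Giorgi's theorem and Schauder
theory, $u$ is smooth and $(O)$ holds. The proof of Lemma \ref{TD}, with
$\mathcal L_XH=\operatorname{tr}(\nabla^2\Phi(X)H)$, gives $(TD)$.

For $(DD)$, let $Z=\nabla\Phi(\nabla u)-\nabla\Phi(c)$. Since $\dv Z=0$,
$$\dv\dv(Z\otimes Z)=\sum_{i,j}\partial_iZ_j\,\partial_jZ_i
=|\mathcal A^{1/2}\,\nabla^2u\,\mathcal A^{1/2}|^2\ge C_0^{-2}|\nabla^2u|^2 .$$
This identity is familiar from second-order regularity theory (\cite{CM},
\cite{GM}). On $U$ we have $|Z|\le C_0\lambda$, so we may take
$M=C_0^2\,Z\otimes Z$.

Theorem \ref{abstract} now applies. The proof of the equivalence of (i)--(iii)
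used only the same three conditions. \fin

We need the following theorem of Kenig and Pipher \cite{KP}. Let $D$ be a bounded
Lipschitz domain, and put $\delta(z)=\dist(z,\partial D)$. Let $\mathcal B$ be a
bounded, uniformly elliptic, locally Lipschitz matrix field on $D$. If
\begin{equation}\label{KP}
\delta(z)\sup_{B(z,\delta(z)/2)}|\nabla\mathcal B|^2\,dz
\end{equation}
is a Carleson measure in $D$, then the elliptic measure of
$\dv(\mathcal B\nabla\,\cdot\,)$ is in $A_\infty$ with respect to surface measure.

\bigskip
\noindent{\bf Proof of Corollary \ref{minimal}:} Let $\Sigma$ be the graph of $u$
over $D$. Modify the radial profile of $\sqrt{1+|\xi|^2}$ beyond
$\|\nabla u\|_\infty$, so that its second derivative stays positive and is
eventually constant. The new integrand satisfies the assumptions of Theorem
\ref{convex}, and $u$ solves its equation.

The proof of \eqref{CM} uses the solution only in $2B\cap\Omega$. Hence
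$\delta\,|\nabla^2u|^2dz$ is a Carleson measure in $D$.

In graph coordinates, the harmonic functions on $\Sigma$ are the solutions of
$\dv(\mathcal B\nabla f)=0$, where
$$\mathcal B=\sqrt{1+|\nabla u|^2}\,
\Big(I-\frac{\nabla u\otimes\nabla u}{1+|\nabla u|^2}\Big).$$
This matrix is bounded and uniformly elliptic, and
$|\nabla\mathcal B|\le C|\nabla^2u|$. Schauder estimates for the functions
$\partial_ku-\text{const}$, together with the Poincar\'e inequality, give
$$\sup_{B(z,\delta(z)/2)}|\nabla^2u|^2
\le C\delta(z)^{-n}\int_{B(z,3\delta(z)/4)}|\nabla^2u|^2 .$$
By Fubini's theorem, \eqref{KP} is a Carleson measure. The graph map is
bi-Lipschitz from $\partial D$ onto $\partial\Sigma$, and the corollary follows.
\fin

\section{Concluding remarks}

Theorem \ref{conj} is proved only for scalar solutions. Step 3 of Proposition
\ref{onederiv} writes $v\,\mathcal A\nabla v$ in terms of $\nabla(v^2)$, and this is
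not possible for a general system. We do not know whether the theorem holds for
$m>1$.

Both proofs of $(DD)$ use the variational structure. In contrast, $(TD)$ and $(O)$
require only ellipticity, bounds on the derivatives of the coefficients, and
interior regularity. Non-variational equations are not treated here. Neither are
the limits $p\to1$ and $p\to\infty$, in which our constants degenerate.

\begin{thebibliography}{FGMS}

\bibitem[BG]{BG} D. L. Burkholder, R. F. Gundy, Distribution function inequalities
for the area integral, {\it Studia Math.} 44 (1972), 527--544.

\bibitem[BGS]{BGS} D. L. Burkholder, R. F. Gundy, M. L. Silverstein, A maximal
function characterization of the class $H^p$, {\it Trans. Amer. Math. Soc.} 157
(1971), 137--153.

\bibitem[CFK]{CFK} L. Caffarelli, E. Fabes, C. Kenig, Completely singular
elliptic-harmonic measures, {\it Indiana Univ. Math. J.} 30 (1981), 917--924.

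\bibitem[Ca]{Ca} A. P. Calder\'on, On the behaviour of harmonic functions at the
boundary; On a theorem of Marcinkiewicz and Zygmund, {\it Trans. Amer. Math. Soc.}
68 (1950), 47--54 and 55--61.

\bibitem[CM]{CM} A. Cianchi, V. Maz'ya, Second-order two-sided estimates in
nonlinear elliptic problems, {\it Arch. Ration. Mech. Anal.} 229 (2018), 569--599.

\bibitem[D1]{D1} B. Dahlberg, Weighted norm inequalities for the Lusin area
integral and the nontangential maximal functions for functions harmonic in a
Lipschitz domain, {\it Studia Math.} 67 (1980), 297--314.

\bibitem[D2]{D2} B. Dahlberg, Poisson semigroups and singular integrals,
{\it Proc. Amer. Math. Soc.} 97 (1986), 41--48.

\bibitem[DKPV]{DKPV} B. Dahlberg, C. Kenig, J. Pipher, G. Verchota, Area integral
estimates for higher order elliptic equations and systems, {\it Ann. Inst. Fourier}
47 (1997), 1425--1461.

\bibitem[DSV]{DSV} L. Diening, B. Stroffolini, A. Verde, Everywhere regularity of
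functionals with $\varphi$-growth, {\it Manuscripta Math.} 129 (2009), 449--481.

\bibitem[FGMS]{FGMS} E. Fabes, N. Garofalo, S. Mar\'{\i}n-Malave, S. Salsa, Fatou
theorems for some nonlinear elliptic equations, {\it Rev. Mat. Iberoamericana} 4
(1988), 227--251.

\bibitem[FS]{FS} C. Fefferman, E. M. Stein, $H^p$ spaces of several variables,
{\it Acta Math.} 129 (1972), 137--193.

\bibitem[GM]{GM} U. Guarnotta, S. Mosconi, A general notion of uniform ellipticity
and the regularity of the stress field for elliptic equations in divergence form,
{\it Anal. PDE} 16 (2023), 1955--1988.

\bibitem[KKPT]{KKPT} C. Kenig, H. Koch, J. Pipher, T. Toro, A new approach to
absolute continuity of elliptic measure, with applications to non-symmetric
equations, {\it Adv. Math.} 153 (2000), 231--298.

\bibitem[KP]{KP} C. Kenig, J. Pipher, The Dirichlet problem for elliptic equations
with drift terms, {\it Publ. Mat.} 45 (2001), 199--217.

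\bibitem[L]{L} J. L. Lewis, Note on a theorem of Wolff, in {\it Holomorphic
functions and moduli I}, Springer, 1988, 93--100.

\bibitem[LN]{LN} J. L. Lewis, K. Nystr\"om, Regularity and free boundary regularity
for the $p$ Laplacian in Lipschitz and $C^1$ domains, {\it Ann. Acad. Sci. Fenn.
Math.} 33 (2008), 523--548.

\bibitem[MW]{MW} J. Manfredi, A. Weitsman, On the Fatou theorem for $p$-harmonic
functions, {\it Comm. Partial Differential Equations} 13 (1988), 651--668.

\bibitem[St]{St} E. M. Stein, On the theory of harmonic functions of several
variables II. Behavior near the boundary, {\it Acta Math.} 106 (1961), 137--174.

\bibitem[U]{U} K. Uhlenbeck, Regularity for a class of non-linear elliptic systems,
{\it Acta Math.} 138 (1977), 219--240.

\bibitem[W]{W} T. Wolff, Gap series constructions for the $p$-Laplacian,
{\it J. Anal. Math.} 102 (2007), 371--394 (manuscript of 1984).

\end{thebibliography}
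\end{document}
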